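\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{{\bf C}}
\newcommand{\HH}{{\bf H}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}

\title[Self-dual networks]{Self-Dual Planar Networks and the Convergence of Discrete Uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a sequence of electrical networks in an $m$-connected planar region converges to a conformal structure. Apart from two non-degeneracy conditions, it is necessary and sufficient for subsequential convergence that the networks and their duals have asymptotically equal conductances between boundary electrodes. No local assumption is made in the interior. We then construct coordinates in which the conductances converge to conformal moduli, the random walks to Brownian motion, and Hersonsky's rectangle-tiled flat surfaces to their classical counterparts. For a disc, self-duality says that the two conductances across each boundary quadrilateral have product tending to $1$.
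\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a bounded planar region whose boundary $\Gamma=\Gamma_1\sqcup\dots\sqcup\Gamma_m$ consists of Jordan curves, with $\Gamma_1$ outermost. A {\it network} in $\Omega$ is a finite connected graph $G$ with conductances $c(e)>0$, embedded in $\Omega\cup\Gamma$. It meets every $\Gamma_j$, and does so only in vertices, its {\it boundary vertices}. These divide $\Gamma$ into arcs, and we require that each face border at most one of them. The {\it dual network} $G^*$ has a vertex for each face, placed on the arc if there is one, and has conductances $1/c$. The one-skeleton of a cellular decomposition becomes a network once its boundary edges are pushed into $\Omega$.

Hersonsky \cite{He}, following Brooks, Smith, Stone and Tutte \cite{BSST}, used the Dirichlet problem on such a network to build a singular flat surface tiled by rectangles, and proposed it as a discrete uniformization of $\Omega$. We ask when this construction converges to a classical uniformization. The drawing of $G$ is only topological, so the limiting conformal structure has to be produced from the conductances.

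An {\it electrode} is a finite union of closed nondegenerate arcs of $\Gamma$. For disjoint electrodes $E,F$, let $C(E,F)$ be the least energy $\sum_e c(e)\,du(e)^2$ of a function equal to $1$ at the vertices in $E$ and to $0$ at those in $F$. Throughout, $(G_n)$ is a sequence of networks whose boundary vertices become dense in $\Gamma$, and $C_n,C_n^*$ denote the conductances of $G_n,G_n^*$.

\begin{Def}\label{def:conv}
The sequence $(G_n)$ {\it converges conformally} if there are a bounded region $\Omega'$ bounded by $m$ disjoint Jordan curves, a homeomorphism $\eta:\Gamma\to\partial\Omega'$, and maps $z_n$ from the vertices of $G_n$ and $G_n^*$ to $\CC$, such that the following hold for both networks.
\begin{enumerate}
\item Uniformly, $z_n-\eta\to0$ at boundary vertices, ${\rm dist}(z_n,\Omega')\to0$, and $z_n(p)-z_n(p^*)\to0$ when the vertex $p$ lies on the face $p^*$.
\item The conductance between disjoint electrodes $E,F$ tends to the modulus of the family of curves joining $\eta(E)$ to $\eta(F)$ in $\Omega'$.
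\item If $h$ is continuous in $\CC$ and harmonic in $\Omega'$, then the discrete harmonic function with boundary values $h\circ\eta$ is uniformly within $o(1)$ of $h\circ z_n$.
\item If $z_n(p_n)\to w$, then the image of the random walk from $p_n$, stopped on $\Gamma$, converges in law, modulo time parametrization, to Brownian motion from $w$ stopped on $\partial\Omega'$.
\end{enumerate}
\end{Def}

Conformal convergence forces boundary points to have zero capacity:
\begin{itemize}
\item[(A)] For each electrode $F$, each $x\in\Gamma\setminus F$ and each $\ep>0$, some arc $I$ with $x$ in its interior has $\limsup_n C_n(I,F)<\ep$.
\end{itemize}
In a disc, one further identity suffices.

\begin{Thm}[The disc]\label{Th:disc}
Let $m=1$ and assume {\rm(A)}. Suppose that for all distinct $a,b,c,d$ in cyclic order on $\Gamma$,
\begin{equation}\label{eq:recip}
C_n([a,b],[c,d])\cdot C_n([b,c],[d,a])\longrightarrow1 .
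\end{equation}
Then every subsequence of $(G_n)$ has a subsequence that converges conformally.
\end{Thm}

The factors in (\ref{eq:recip}) are the aspect ratios of two rectangle tilings. Thus their reciprocity alone forces each limit to be the classical function of a cross-ratio, after a reparametrization of $\Gamma$. It also forces the random walk to be Brownian in the interior. For general $m$ we use two more conditions.
\begin{itemize}
\item[(B)] $C_n(E,F)-C_n^*(E,F)\to0$ for all disjoint electrodes $E,F$.
\item[(C)] $\liminf_n C_n(E,\Gamma\setminus E)>0$ for each nonempty proper union $E$ of components of $\Gamma$.
\end{itemize}

\begin{Thm}[The general case]\label{Th:main}
Conditions {\rm(A), (B)} and {\rm(C)} hold if and only if every subsequence of $(G_n)$ has a subsequence that converges conformally.
\end{Thm}

No bound on degrees or conductances is assumed, and no symmetry or stationarity.

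For $m\ge2$, let $g_n$ be the harmonic function on $G_n$ equal to $1$ on $\Gamma_1$ and to $0$ on the other components. In the flat surface $S_n$ of \cite{He}, the edge $e$ is a rectangle of height $|dg_n(e)|$ and width $c(e)|dg_n(e)|$. The area of $S_n$ is the energy of $g_n$, and its boundary lengths are the currents through the $\Gamma_j$.

\begin{Cor}[Convergence of the flat surfaces]\label{Cor:flat}
Pass to a subsequence furnished by Theorem~\ref{Th:main}. Let $g$ solve the same Dirichlet problem in $\Omega'$, extended by constants outside, and let $S$ be $\Omega'$ with the flat cone metric $|dg+i\,{*dg}|$. Then the area and boundary lengths of $S_n$ tend to those of $S$. Both flat coordinates converge: $g_n-g\circ z_n\to0$ uniformly, and
$$\sum_{e^*\in\gamma_n}c(e)\,dg_n(e)\longrightarrow\int_\gamma *dg$$
for dual paths $\gamma_n$ whose images converge uniformly to a curve $\gamma$.
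\end{Cor}

These results rest on a rigidity theorem for the argument principle. For a function $f=\sum f_le^{ils}$ on the circle, put $[f]^2=2\pi\sum|l||f_l|^2$, and let $f_+,f_-$ be its parts of positive and negative frequency. We say that $f\in H^{1/2}$ satisfies the {\it argument principle} if
\begin{equation}\label{eq:arg}
\oint P(f)\,d\Im f\ge0
\end{equation}
for every smooth real $P(x+iy)$ with bounded gradient and $\partial P/\partial x\ge0$. For smooth $f$ this means that all winding numbers of $f$ are nonnegative.

\begin{Thm}[Rigidity of the argument principle]\label{Th:rigid}
Let $A$ be a closed complex subspace of $H^{1/2}$ of the circle which contains the constants and projects onto the functions of positive frequency. Suppose that for some $\kappa<1$, every $f\in A$ satisfies $[f_-]\le\kappa[f_+]$ and the argument principle. Then $A$ is the closure of the polynomials in a homeomorphism of the circle onto a quasicircle.
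\end{Thm}

Here is the plan of the proof. A discrete harmonic function and its conjugate map each edge to a positively oriented rectangle, so their boundary values satisfy the argument principle. Such pairs form a real vector space, and self-duality makes the limit space complex. The main difficulty is that pairs cannot be multiplied. We recover multiplication by constructing a family $\psi_k$ of exponential type in the limit space. The argument principle shows that $\partial_k\log\psi_k$ is univalent, and Liouville's theorem then shows that it does not depend on $k$. Hence $\psi_k=e^{k\eta}$. These functions omit the value $0$ in the interior of the network as well, and this identifies the harmonic measures.

Section 1 collects facts about networks. In \S2 we construct the limit space, \S3 contains the proof of Theorem~\ref{Th:rigid}, and \S4 contains the proofs of the other results.

\begin{Rem}
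Conformal structures were extracted from combinatorial moduli by Cannon \cite{Ca}, and from metric surfaces by Bonk and Kleiner \cite{BK} and Rajala \cite{Ra}. Condition (\ref{eq:recip}) is an exact form of Rajala's reciprocality, imposed only on the boundary. Those theorems allow bounded distortion, but their hypotheses concern all interior locations and scales.

Convergence of square tilings and discrete harmonic functions is known for networks that come with a suitable Euclidean drawing: the square lattice \cite{GP} and orthodiagonal maps \cite{GJN,BP}. Bertacco, Gwynne and Sheffield \cite{BGS} deduce convergence of tilings from an invariance principle for a network and its dual. Basok, Chelkak, Laslier and Russkikh \cite{BCLR} treat general Tutte embeddings under an interior hypothesis relating them to their duals. In the conformal case, a relation of that kind is the conclusion of Lemma~\ref{le:interior} below.

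The use of planar duality for conductivities goes back to Keller \cite{Ke}. For one uniformly elliptic conductivity, the analogue of Theorem~\ref{Th:disc} for the full response operator follows from the solution of Calder\'on's problem \cite{AP,APL}. The functions $\psi_k$ are modeled on the exponentially growing solutions used there, and on the Baker function of \cite{SW}. Recovering a surface from an algebra of boundary values is Belishev's method \cite{Be}; here the existence of the algebra is what must be proved. Lemma~\ref{le:interior} adapts the Gleason--Kahane--\.Zelazko argument, in the real-linear form of \cite{KS}.
\end{Rem}

\section{Preliminaries - networks, duality and rectangles}

Let $G$ be a network in $\Omega$. If $u$ is given on the boundary vertices, its harmonic extension has energy
$$\En_G(u)=\frac12\iint(u(s)-u(t))^2\,dJ_G(s,t),$$
where $J_G$, the {\it response}, is a symmetric nonnegative measure on pairs of distinct boundary vertices. We write $\En_G(u,w)$ for the associated bilinear form. Clearly $J_G(E\times F)\le C(E,F)$.

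We need two facts for $m=1$. If $X_1,\dots,X_4$ are disjoint arcs in cyclic order, then
\begin{equation}\label{eq:tp}
J_G(X_1\times X_3)\,J_G(X_2\times X_4)\le J_G(X_1\times X_2)\,J_G(X_3\times X_4).
\end{equation}
This is the nonnegativity of the circular minors of order two \cite{CdV,CIM}. Also, the minimizer defining the conductance between two arcs is monotone along each of the two remaining arcs. Otherwise the maximum principle would give two disjoint paths with interlaced endpoints.

Return to general $m$. Orient $\Gamma$ with $\Omega$ on its left, and orient the dual edge $e^*$ from the right of $e$ to its left. For $u$ on $G$ and $v$ on $G^*$, summation by parts gives
$$\sum_e du(e)\,dv(e^*)=\oint u\,dv=-\oint v\,du .$$
Here $\oint u\,dv$ is the sum, over boundary vertices $p$, of $u(p)$ times the increment of $v$ across $p$. Consequently
\begin{equation}\label{eq:stokes}
\Big|\oint u\,dv\Big|^2\le\En_G(u)\,\En_{G^*}(v).
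\end{equation}

We call $(u,v)$ a {\it conjugate pair} if $dv(e^*)=c(e)\,du(e)$ for all $e$. A harmonic function $u$ has a conjugate exactly when its net current through each $\Gamma_j$ is zero. In a conjugate pair both functions are harmonic, their energies agree, and
\begin{equation}\label{eq:green}
\En_G(u,w)=\oint w\,dv,\qquad \En_{G^*}(v,w)=-\oint w\,du .
\end{equation}

A conjugate pair assigns to $e$ the rectangle $R_e$ with corners $u(p)+iv(p^*)$, where $p$ is an end of $e$ and $p^*$ an end of $e^*$. It has area $c(e)\,du(e)^2$, and is either a point or positively oriented. The alternating primal and dual vertices along $\Gamma$ give $m$ closed {\it boundary polygons}. Their sum equals $\sum_e\partial R_e$ as a chain. Hence almost every point lies in as many rectangles as the total winding number of these polygons about it. The union of the rectangles is connected and contains the polygons.

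\begin{Lem}\label{le:omit}
Suppose that the boundary values of conjugate pairs on $G_n$ converge uniformly to a continuous $f:\Gamma\to\CC$. Let $\Gamma'$ be a nonempty union of components, with $f$ constant on each of the others. If $w\notin f(\Gamma')$ and $f|_{\Gamma'}$ has total winding number zero about $w$, then for large $n$ the rectangles avoid a fixed disc about $w$.
\end{Lem}

\begin{proof}
Take a closed disc about $w$ which misses $f(\Gamma')$ and whose boundary circle misses $f(\Gamma)$. For large $n$ the winding number vanishes near this circle, so no nondegenerate rectangle meets it. The union of the rectangles is connected and has a point outside the disc. Therefore it misses the disc.
\end{proof}

\section{The limit of the boundary response}

Assume (A), (B) and (C). We use (B) only in the following weaker form, and for $m=1$ only for single arcs.
\begin{itemize}
\item[(B$'$)] If $E,F$ lie in the interiors of disjoint electrodes $E',F'$, then $C_n(E,F)\le C_n^*(E',F')+o(1)$ and $C_n^*(E,F)\le C_n(E',F')+o(1)$.
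\end{itemize}
Write $\En_n,J_n,\En_n^*,J_n^*$ for the energies and responses. Identify each $\Gamma_j$ with the unit circle and let $|s-t|$ be the arc distance, taken to be $10$ between different components.

By (A) and compactness we have {\it cutoffs}. For each $\ep>0$ there is $\rho\in(0,\ep)$ such that, for large $n$ and every $x\in\Gamma$, some $\chi_x$ with values in $[0,1]$ satisfies
\begin{equation}\label{eq:cut}
\chi_x(s)=1\ \text{ if }|s-x|\le\rho,\quad
\chi_x(s)=0\ \text{ if }|s-x|\ge\ep,\quad \En_n(\chi_x)\le\ep .
\end{equation}
We take $\chi_x$ piecewise constant in $x$. By (B$'$) there are also cutoffs $\chi_x^*$ for $G_n^*$.

In particular each sequence $C_n(E,F)$ is bounded. Pass to a subsequence along which $J_n\to J$ and $J_n^*\to J^*$ vaguely off the diagonal. By (\ref{eq:cut}), neither limit charges a set $\{x\}\times(\Gamma\setminus\{x\})$.

\begin{Lem}
We have $J=J^*$.
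\end{Lem}

\begin{proof}
Let $X,Y$ be disjoint closed arcs. Let $M$ be one of the arcs between them if they lie on the same component, and let $M$ be empty otherwise. Denote by $C_n(S,\ep)$ the least energy of a function that equals $1_S$ outside the open $\ep$-neighborhood of $\partial S$. Put
$$\Sigma_n(\ep)=C_n(M\cup X,\ep)+C_n(M\cup Y,\ep)-C_n(M,\ep)-C_n(M\cup X\cup Y,\ep).$$
For small $\ep$, the minimizers for $M\cup X$ and $M\cup Y$ can be written as $u+\alpha$ and $u+\beta$, where $u$ is admissible for $M$ and $u+\alpha+\beta$ for $M\cup X\cup Y$. To see this, let $u$ be the second minimizer near $X$ and the first elsewhere. The functions $\alpha,\beta$ take values in $[0,1]$ and equal $1_X,1_Y$ except within $\ep$ of the endpoints. Now
$$\En_n(u+\alpha)+\En_n(u+\beta)-\En_n(u)-\En_n(u+\alpha+\beta)=2\iint\alpha(s)\beta(t)\,dJ_n,$$
so this integral bounds $\Sigma_n(\ep)$ from below. Starting with the other two minimizers gives an upper bound of the same form. Therefore
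$$\lim_{\ep\to0}\limsup_n|\Sigma_n(\ep)-2J(X\times Y)|=0,$$
and likewise for the dual. Along a further subsequence, the monotone functions $\ep\mapsto C_n(S,\ep)$ and $\ep\mapsto C_n^*(S,\ep)$ converge. By (B$'$) their limits agree outside a countable set. Hence $J(X\times Y)=J^*(X\times Y)$.
\end{proof}

\begin{Lem}\label{le:infinite}
If $S$ is an arc with distinct endpoints $x,y$, then $J(S\times(\Gamma\setminus S))=\infty$.
\end{Lem}

\begin{proof}
Take $\chi_x^*$ with small parameters $\ep,\rho$, and then $\chi_x,\chi_y$ with parameter $\ep'<\rho$. The function $u=(1-\max(\chi_x,\chi_y))1_S$ has $\limsup\En_n(u)\le2\ep'+J(S\times(\Gamma\setminus S))$. Also $|\oint\chi_x^*\,du|=1$ for large $n$. By (\ref{eq:stokes}), $1\le\ep\big(2\ep'+J(S\times(\Gamma\setminus S))\big)$, and $\ep$ is arbitrary.
\end{proof}

Self-duality now supplies a regularity that was not assumed.

\begin{Lem}\label{le:kernel}
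After each $\Gamma_j$ is reparametrized, $J\le C|s-t|^{-2}\,ds\,dt$ on $\Gamma_j\times\Gamma_j$, and the marginals of $J$ on $\Gamma_i\times\Gamma_j$, $i\ne j$, have bounded densities.
\end{Lem}

\begin{proof}
Let $P_1,\dots,P_4$ be consecutive arcs of $\Gamma_j$. Take the minimizer between closed arcs $P_1',P_3'$ in the interiors of $P_1,P_3$, and let $c_n$ be its energy. Then $J_n(P_1'\times P_3')\le c_n$. Its conjugate has energy $c_n$ and, for large $n$, is constant on $P_2$ and on $P_4$, with values differing by $c_n$. So $J_n^*(P_2\times P_4)\le1/c_n$. It follows that
\begin{equation}\label{eq:interlace}
J(P_1\times P_3)\,J(P_2\times P_4)\le1 .
\end{equation}

Let $G_n^j$ be obtained by wiring each $\Gamma_i$, $i\neq j$, into one interior vertex. This is a network in a disc bounded by $\Gamma_j$. Eliminating the new vertices shows that its response tends to
$$K=J+\sum_{i,i'\ne j}(L^{-1})_{ii'}\,\sigma_i\otimes\sigma_{i'}\quad\text{on }\Gamma_j\times\Gamma_j,$$
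where $\sigma_i=J(\,\cdot\times\Gamma_i)$ and $L=\big(\lim\En_n(1_{\Gamma_i},1_{\Gamma_{i'}})\big)_{i,i'\ne j}$. By (C), $L$ is positive definite. Its off-diagonal entries are nonpositive, so $L^{-1}$ has nonnegative entries. Thus $K\ge J$, the mass $b$ of $K-J$ is finite, and $K$ satisfies (\ref{eq:tp}).

Fix a closed arc $T\subset\Gamma_j$ and put $\mu_T=K(T\times\cdot\,)$ on $\Gamma_j\setminus T$. This measure has no atoms. Let $X,Y$ be disjoint closed arcs of $\Gamma_j\setminus T$, and suppose that the arc between them has measure $\lambda>0$. Cut that arc into $P_1,\dots,P_4$ of measure $\lambda/4$, starting next to $X$. Apply (\ref{eq:tp}) to $(X,P_{i+2},Y,T)$ and then to $(T,X,P_i,P_{i+2})$. For $i=1,2$ we get
$$(\lambda/4)^2K(X\times Y)\le\mu_T(X)\,\mu_T(Y)\,K(P_i\times P_{i+2}).$$
By (\ref{eq:interlace}),
\begin{equation}\label{eq:density}
K(X\times Y)\le16(1+b)\,\lambda^{-2}\mu_T(X)\,\mu_T(Y).
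\end{equation}

If $S$ were a maximal open arc with $\mu_T(S)=0$, then (\ref{eq:density}) would give $K(S\times(\Gamma_j\setminus S))=0$. This contradicts Lemma~\ref{le:infinite}, since $J$ is finite between different components. So $\mu_T$ has full support. Taking $Y=T'$ in (\ref{eq:density}) shows that for disjoint $T,T'$, the measures $\mu_T$ and $\mu_{T'}$ are locally comparable off $T\cup T'$. Patch two such measures into a finite measure on $\Gamma_j$, and use it, normalized, as arc length. Then (\ref{eq:density}) and compactness give $K\le C|s-t|^{-2}ds\,dt$. Finally, $(L^{-1})_{ii}\,\sigma_i\otimes\sigma_i\le K$ shows that $\sigma_i$ has bounded density.
\end{proof}

We keep these parametrizations; (\ref{eq:cut}) remains valid. Let $\HH=H^{1/2}(\Gamma,\CC)$, and let $\HH_+$ consist of the functions with only positive frequencies. The seminorm $[f]^2$ and the integral $\oint$ are now summed over the components. Recall that $[f]^2$ is comparable to $\sum_j\iint_{\Gamma_j\times\Gamma_j}|f(s)-f(t)|^2|s-t|^{-2}ds\,dt$, and that $\oint w\,df$ is a bounded bilinear form on $\HH$. By Lemma~\ref{le:kernel}, so is
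$$\En(f,w)=\frac12\iint(f(s)-f(t))(w(s)-w(t))\,dJ .$$
Define the closed {\it complex} subspace
$$A=\Big\{f\in\HH:\ \En(f,w)=-i\oint w\,df\ \text{ for all }w\in\HH\Big\}.$$

\begin{Lem}\label{le:limit}
Let $(u_n,v_n)$ be conjugate pairs whose boundary values have uniformly bounded variation and converge uniformly to a continuous $f=u+iv$. Then $f\in A$, $\En_n(u_n)\to\En(u)$, and $f$ satisfies {\rm(\ref{eq:arg})}.
\end{Lem}

\begin{proof}
The energies $\En_n(u_n)=\En_n^*(v_n)=\oint u_n\,dv_n$ tend to $\oint u\,dv$. So $\En(u)$ and $\En(v)$ are finite. Let $w$ be real and Lipschitz. Its discrete energy need not be bounded, and we replace it by
$$w_n(s)=w(s)-\int_{s-\ep}^s\chi_x(s)\,w'(x)\,dx=w(s)+O(\ep).$$
For $s<t<s+\ep$,
$$w_n(t)-w_n(s)=\int_s^t(1-\chi_x(t))\,w'\,dx-\int_{s-\ep}^s(\chi_x(t)-\chi_x(s))\,w'\,dx .$$
The first term is $O(t-s)$ and vanishes for $t-s\le\rho$. The second has $L^2(J_n)$-norm $O(\sqrt\ep)$, by Minkowski's inequality. By Lemma~\ref{le:kernel}, $\iint\min(|s-t|,\ep)^2dJ=O(\ep)$. Hence
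$$w_n(t)-w_n(s)-(w(t)-w(s))1_{|s-t|>\rho}$$
has $L^2(J_n)$-norm $O(\sqrt\ep)$ for large $n$. In the identity $\En_n(u_n,w_n)=\oint w_n\,dv_n$, let $n\to\infty$ and then $\ep\to0$. We obtain $\En(u,w)=\oint w\,dv$. Since $J^*=J$, the same argument on the dual gives $\En(v,w)=-\oint w\,du$.

These identities show that $df\in H^{-1/2}$. Thus $f\in\HH$, and by density $f\in A$. In particular $\En(u)=\oint u\,dv$. The integral in (\ref{eq:arg}) is the limit of $\sum_e\iint_{R_e}\partial P/\partial x\ge0$.
\end{proof}

We next produce such limits. Let $Q=(a,b,c,d)$ be four rational multiples of $2\pi$, in cyclic order on $\Gamma_j$. Let $u_n$ be the minimizer on $G_n^j$ equal to $1$ on $[b,c]$ and to $0$ on $[d,a]$. On $G_n$ it has bounded energy and a conjugate $v_n$.

Along $\Gamma_j$, the function $u_n$ is monotone on the {\it gaps} $(a,b)$ and $(c,d)$, while $v_n$ is constant there and monotone on the two electrodes. So both have bounded variation and are monotone near each point. Pairing them with cutoffs in (\ref{eq:stokes}) shows that they are asymptotically equicontinuous. On another component $\Gamma_i$, $u_n$ is constant and $|dv_n|\le J_n(\,\cdot\times(\Gamma\setminus\Gamma_i))$, which gives the same conclusions. By (C), $J^*=J$ and the energy bound, $v_n$ is bounded once a constant is subtracted.

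Passing to a subsequence, we get uniform limits $f_Q\in A$ for all $Q$. Let $A_0$ be the real span of the $f_Q$ and the complex constants.

\begin{Pro}\label{pr:A}
The space $A$ has the following properties.
\begin{itemize}
\item[(i)] $\oint f\,dg=0$ for $f,g\in A$.
\item[(ii)] The map $f\mapsto f_+$ sends $A$ onto $\HH_+$, its kernel consists of the constants, and $[f_-]\le\kappa[f_+]$ for some $\kappa<1$.
\item[(iii)] Every $f\in A$ satisfies {\rm(\ref{eq:arg})}.
\item[(iv)] Every H\"older continuous $f\in A$ is the uniform limit of the boundary values of conjugate pairs with $\En_n(u_n)\to\En(\Re f)$.
\end{itemize}
\end{Pro}

\begin{proof}
On $A$, the form $\En(f,g)=-i\oint g\,df$ is both symmetric and antisymmetric. This gives (i), and $\En(\Re f)=\En(\Im f)$. The definition of $A$ gives $[f]^2\le C\En(f,\bar f)$. It also shows that $f$ is $\En$-orthogonal to locally constant functions, so that $\En(\Re f)\le C[\Re f]^2$. Using (C) to compare mean values on different components, we conclude that
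\begin{equation}\label{eq:norms}
[\Re f],\quad \En(f,\bar f)^{1/2},\quad \inf_{c\in\CC}\|f-c\|_\HH\quad\text{are comparable on }A.
\end{equation}

Let $w$ be the continuous function equal to $1$ on $[b,c]$, linear on the gaps of $Q$, and zero elsewhere. Cut each gap into $N$ equal arcs. Let $Q_1,\dots,Q_N$ be the quadruples whose two gaps are arcs on which $w$ has the same range. Put
$$\tau_l=\Re f_{Q_l},\qquad f_N=u_N+iv_N=\frac1N\sum_lf_{Q_l}.$$
Then $|u_N-w|\le1/N$ on $\Gamma_j$. If $\phi$ is the piecewise linear function associated in the same way with $Q_l$, then $\En(\tau_l,\phi)=\oint\phi\,d\Im f_{Q_l}=\En(\tau_l)$. Hence $\En(\tau_l)\le\En(\phi)\le C\log N$. A pair of points with $|s-t|<1/N$ is distinguished by boundedly many $\tau_l$. Splitting the double integral at this distance gives
\begin{equation}\label{eq:rate}
[u_N-w]^2\le \frac CN+\frac C{N^2}\sum_l[\tau_l]^2\le\frac{C\log N}N .
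\end{equation}
By (\ref{eq:norms}), $f_N$ converges in $\HH$ after constants are subtracted.

We claim that the convergence is uniform along powers of $2$. The measure $d\Im f_{Q_l}$ has total variation $2\En(\tau_l)=O(\log N)$ on $\Gamma_j$. By Lemma~\ref{le:kernel}, it has density $O(1/r)$ at distance $r$ from the gaps of $Q_l$. So $v_N$ varies by $O(\log N/N)$ on each arc of length $1/N$. Given an arc $S$, choose $\phi$ with values in $[0,1]$ and $\|\phi\|_\HH^2\le C\log N$, equal to $1_S$ outside two such arcs. Since $\oint\phi\,d(v_N-v_{2N})=\En(u_N-u_{2N},\phi)$, (\ref{eq:rate}) gives
$$\Big|\int_Sd(v_N-v_{2N})\Big|\le\frac{C\log N}{\sqrt N}.$$
This is summable along powers of $2$, and the claim follows.

The functions $w$ and the locally constant functions span the piecewise linear functions with rational breakpoints. These are dense among real functions in $\HH$. By (\ref{eq:norms}), $A_0$ is dense in $A$, and every real function in $\HH$ is the sum of an element of $\Re A$ and a locally constant function.

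For (iii), let $f^{(l)}\in A_0$ tend to $f$. Then $P(f^{(l)})\to P(f)$ weakly in $\HH$, so (\ref{eq:arg}) passes to the limit.

For (iv), Lemma~\ref{le:kernel} gives $|\En(u,\phi)|\le C_\alpha\|u\|_{C^\alpha}(\|\phi\|_\infty+{\rm Var}\,\phi)$. So for $f\in A$, the oscillation of $\Im f$ on each component is at most $C_\alpha\|\Re f\|_{C^\alpha}$. A H\"older function in $\HH$ is a limit of piecewise linear functions in $\HH\cap C^\alpha$, for small $\alpha$. By the claim and (\ref{eq:norms}), a H\"older $f\in A$ is therefore a limit of elements of $A_0$, both uniformly and in $\HH$. Lemma~\ref{le:limit} and a diagonal choice give (iv).

Finally, $\En(f,\bar f)=[f_+]^2-[f_-]^2$ on $A$. With (\ref{eq:norms}), this proves (ii) except for surjectivity, and shows that the range is closed. Let $g\in\HH_+$ be orthogonal to the range for $[\,\cdot\,]$. Then $\En(f,\bar g)=0$ for all $f\in A$. Write $\bar g=f_1+\bar f_2+t$, with $f_1,f_2\in A$ and $t$ locally constant. Taking $f=f_2$ shows that $f_2$ is constant. Then $(f_1)_+=0$, so $f_1$ is constant and $g=0$.
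\end{proof}

\section{Rigidity of the argument principle}

Attach to each circle $\Gamma_j$ a {\it cap} $D_j=\{|\zeta|>1\}\cup\{\infty_j\}$.

\begin{Thm}\label{Th:caps}
Let $A\subset\HH$ be a closed complex subspace with properties {\rm(i)--(iii)}. Then there is a H\"older continuous $\eta\in A$ which extends to a meromorphic function $z$ on the caps, with a simple pole at $\infty_1$ as its only pole. On each cap, $z$ is constant or is a conformal map onto a quasidisc, and these quasidiscs are disjoint.

Moreover, there is an entire $A$-valued function $k\mapsto\psi_k$ of exponential type, with $\psi_0=1$ and $\partial_k\psi_k|_{k=0}=\eta$. It equals $e^{k\eta}$ on each circle where $\eta$ is nonconstant, and is constant on each of the others.
\end{Thm}

\begin{proof}
{\it Counting zeros.} Let $F$ be holomorphic on the punctured caps, with boundary values in $A$. By Stokes' theorem, $\sum_j\oint_{|\zeta|=r}P(F)\,d\Im F$ increases with $r$. By (iii), its limit as $r\downarrow1$ is nonnegative. Taking for $\partial P/\partial x$ a bump function at $0$, we see that the total winding number of $F$ on the circles $|\zeta|=r$ is nonnegative whenever it is defined.

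Suppose in addition that $F$ is holomorphic on $D_2,\dots,D_m$, and that $F=e^{k\zeta}h$ on $D_1$, with $h\not\equiv0$ meromorphic at $\infty_1$. Letting $r\downarrow1$ gives:
\begin{itemize}
\item[($*$)] The zeros of $h$ in $D_1$, together with the zeros of $F$ in those other caps where $F\not\equiv0$, number at most the order of the pole of $h$ at $\infty_1$.
\end{itemize}
The order is $0$ if there is no pole. Caps where $F\equiv0$ are handled by adding a small constant to $F$, for fixed $r$.

{\it Construction of $\psi_k$.} Let $g=\sum_{l\ge0}g_l\zeta^l\in H^{1/2}$. By (ii), exactly one element of $A$ has nonnegative-frequency part $g$ on $\Gamma_1$ and has no positive frequencies on the other circles. It depends boundedly on $g$. Let $Tg$ be its negative-frequency part on $\Gamma_1$.

We work on the circle $|\zeta|=2$, with the projections $\Pi_{\ge0},\Pi_{<0}$ of $L^2$. There $T$ is compact from $\Pi_{\ge0}L^2$ to $\Pi_{<0}L^2$, since it factors through the unit circle. Consider the equation
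\begin{equation}\label{eq:baker}
\Pi_{<0}\big(e^{k\zeta}(1+h)\big)=T\,\Pi_{\ge0}\big(e^{k\zeta}(1+h)\big),\qquad h\in\Pi_{<0}L^2 .
\end{equation}
The operator $h\mapsto\Pi_{<0}(e^{k\zeta}h)$ has inverse $h\mapsto\Pi_{<0}(e^{-k\zeta}h)$. So (\ref{eq:baker}) is Fredholm of index zero.

Let $h$ solve the homogeneous equation, and put $g=\Pi_{\ge0}(e^{k\zeta}h)$. The function $g+Tg$ on $1<|\zeta|<2$ and the function $e^{k\zeta}h$ on $|\zeta|>2$ have the same boundary values on $|\zeta|=2$, so they continue each other. Since $h(\infty_1)=0$, ($*$) forces $h=0$.

Hence (\ref{eq:baker}) has a unique solution $h_k$, which is entire in $k$. We obtain an entire family $\psi_k\in A$, holomorphic on $D_2,\dots,D_m$ and equal to $e^{k\zeta}(1+h_k)$ on $D_1$. By uniqueness, $\psi_0=1$. By ($*$), $1+h_k$ has no zeros in $D_1$, and on each other cap $\psi_k$ is either zero-free or identically zero.

{\it Liouville's theorem.} Put $Z_k=\partial_k\psi_k/\psi_k$. On $D_1$ we have $Z_k=\zeta+O(1/\zeta)$. Apply ($*$) to $\partial_k\psi_k-c\psi_k$, for every $c\in\CC$. It shows that $Z_k$ is injective on the union of the caps on which it is defined and nonconstant. By the area theorem, the Laurent coefficients of $Z_k$ on $D_1$ are bounded. They are entire in $k$, and hence constant. Thus on $D_1$ we have $Z_k=z:=Z_0$ and $\psi_k=e^{kz}$.

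On another cap, $Z_k(\zeta)$ is meromorphic in $k$. If it is independent of $\zeta$, then $\psi_k$ is constant on this cap for every $k$. Otherwise $Z_k$ is nonconstant for $k$ outside a discrete set. For these $k$ it omits $z(D_1)$, which contains $\{|w|>2\}$ by Koebe's theorem. Liouville's theorem again gives $Z_k=z$ and $\psi_k=e^{kz}$. Let $\eta\in A$ be the boundary function of $z$.

{\it Regularity on $\Gamma_1$.} Differentiating at $k=0$ shows that every polynomial $q(z)$ on $D_1$ comes from an element of $A$ with no positive frequencies on the other circles. By (ii), $[q(z)_-]\le\kappa[q(z)_+]$ on $\Gamma_1$. Written in terms of Faber polynomials, this says that the Grunsky operator of $z$ has norm at most $\kappa$. A univalent function with Grunsky norm less than $1$ extends quasiconformally to the sphere \cite[\S9.4]{Po}. So $z(D_1)$ is a quasidisc and $\eta$ is H\"older on $\Gamma_1$. Since $\psi_k$ depends boundedly on $e^{k\eta}|_{\Gamma_1}$, it has exponential type.

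{\it The other circles.} Let $z',\psi'_k$ be constructed with $D_j$ in the role of $D_1$. Write $z'=b+a/\zeta+\cdots$ on $D_1$. Whether or not $z'$ is constant there, the coefficient of $1/\zeta$ in $\psi'_k$ is $kae^{kb}$. By (i), $\oint\psi_k'\,d\eta=0$. Only $\Gamma_1$ and $\Gamma_j$ contribute, so on a large circle in $D_j$,
$$\oint e^{kz'}\,dz=-2\pi i\,kae^{kb}\qquad(k\in\CC).$$
Near $\infty_j$, $z$ is a power series in $1/z'$, and these integrals determine its nonconstant terms. Therefore $z={\rm const}+a/(z'-b)$ on $D_j$. If $a\ne0$, then $b$ lies in the open set $z'(D_1)$, which is disjoint from $z'(D_j)$. So $z(D_j)$ is a bounded quasidisc and $\eta$ is H\"older on $\Gamma_j$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{Th:rigid}.}
For $m=1$ the proof above does not use (i). The polynomials in $\eta$ lie in $A$, and their positive parts are dense in $\HH_+$. By (ii) they are dense in $A$. \hfill$\Box$

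\section{Convergence in an $m$-connected region}

We keep the subsequence of \S2, and apply Theorem~\ref{Th:caps} to the space of Proposition~\ref{pr:A}.

\subsection{The coordinates}
Let $\Gamma'$ be the union of the circles on which $\eta$ is nonconstant, and let $\Lambda\subset\CC$ be the compact complement of the quasidiscs. The total winding number of $\eta|_{\Gamma'}$ is $0$ outside $\Lambda$ and $1$ on $\Lambda\setminus\eta(\Gamma')$.

By (iv), choose conjugate pairs $(x_n,x_n^*)$ and $(y_n,y_n^*)$ approximating $\eta$ and $-i\eta$. Define
$$z_n=x_n+iy_n\ \text{ on }G_n,\qquad z_n=-y_n^*+ix_n^*\ \text{ on }G_n^* .$$
Both maps are harmonic, their boundary values tend uniformly to $\eta$, and
\begin{equation}\label{eq:ortho}
dz_n(e^*)=i\,c(e)\,dz_n(e).
\end{equation}
Let $H_n$ denote harmonic extension from the boundary, in either network.

\begin{Lem}\label{le:interior}
Uniformly, $z_n(p)-z_n(p^*)\to0$ for $p$ on $p^*$, ${\rm dist}(z_n,\Lambda)\to0$, and $H_n(\eta^2)-z_n^2\to0$ on both networks.
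\end{Lem}

\begin{proof}
Let $p_n$ lie on $p_n^*$. It suffices to consider subsequences along which the harmonic measures from these vertices converge, say to $\omega$ and $\omega^*$. Put $U(k)=\int\psi_k\,d\omega$ and $U^*(k)=\int\psi_k\,d\omega^*$. These are entire functions of exponential type, equal to $1$ at $0$.

For $\lambda\ne0$, the function $\lambda\psi_k$ is H\"older, and on $\Gamma'$ it has a continuous logarithm. Approximate it by conjugate pairs and evaluate them at $(p_n,p_n^*)$. Lemma~\ref{le:omit} gives
$$\Re(\lambda U(k))+i\Im(\lambda U^*(k))\ne0\qquad(\lambda\ne0).$$
This means that $\Re(U\overline{U^*})$ never vanishes. In particular $U$ and $U^*$ have no zeros, so $U=e^{kw}$ and $U^*=e^{kw^*}$ by Hadamard's theorem. The argument of $U\overline{U^*}$ is $\Im(k(w-w^*))$, and therefore $w=w^*$.

Taking for $p_n$ boundary vertices tending to a given point shows that $\psi_k=e^{k\eta}$ on all of $\Gamma$. In general, then, both measures give $\eta$ the mean $w$ and $\eta^2$ the mean $w^2$. Lemma~\ref{le:omit} with $f=\eta$ shows that $w\in\Lambda$.
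\end{proof}

In particular the edges become uniformly short. We draw them as segments.

\begin{Lem}\label{le:energy}
If $\beta$ is a continuous real $1$-form near $\Lambda$, then in either network
$$\sum_ec(e)\Big(\int_{z_n(e)}\beta\Big)^2\longrightarrow\iint_\Lambda|\beta|^2 .$$
\end{Lem}

\begin{proof}
Let $a,b$ be real with $a^2+b^2=1$. The pair $(ax_n+by_n,\,ax_n^*+by_n^*)$ has limiting boundary values $(a-ib)\eta$. Its rectangle $R_e$ lies within $o(1)$ of $(a-ib)z_n(e)$. For large $n$ the rectangles cover each compact subset of $(a-ib)(\Lambda\setminus\eta(\Gamma))$ exactly once, up to a null set. So the measures which place mass $c(e)(a\,dx_n+b\,dy_n)^2$ at $z_n(e)$ converge vaguely to area on the open set $\Lambda\setminus\eta(\Gamma)$.

No mass accumulates elsewhere. Indeed, $\eta(\Gamma)$ has area zero, and by (iv) the energies of $x_n$ and $y_n$ both tend to $\oint\Re\eta\,d\Im\eta={\rm Area}(\Lambda)$. Polarization in $(a,b)$ proves the assertion for $G_n$, and (\ref{eq:ortho}) transfers it to $G_n^*$.
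\end{proof}

If $\beta$ is closed, its integrals along dual edges define a flow on $G_n$ with no sources at interior vertices. By Lemma~\ref{le:energy}, the energy of this flow tends to $\iint_\Lambda|\beta|^2$.

\begin{Lem}
We have $\Gamma'=\Gamma$, and the quasidiscs have disjoint closures.
\end{Lem}

\begin{proof}
The set $N=\eta(\Gamma\setminus\Gamma')$ is finite. There are smooth $\phi$, equal to $1$ near $N$, with arbitrarily small support and Dirichlet integral. Applying Lemma~\ref{le:energy} to $d\phi$ gives $J((\Gamma\setminus\Gamma')\times F)=0$ for every closed arc $F\subset\Gamma'$ whose image misses $N$. Only finitely many points of $\Gamma'$ are mapped to $N$. Hence $J((\Gamma\setminus\Gamma')\times\Gamma')=0$, and (C) gives $\Gamma'=\Gamma$.

Suppose that $z(D_i)$ and $z(D_j)$, $i\ne j$, have a common boundary point $w_0$. Join finite points $a\in z(D_i)$ and $b\in z(D_j)$ by a simple arc which lies in these quasidiscs except at $w_0$. Off this arc, $\theta=\frac1{2\pi}\arg\frac{w-a}{w-b}$ has a branch that is bounded near $w_0$. Let $\phi$ be smooth and equal to $1$ near $w_0$, with small support and Dirichlet integral. Then $\beta=\phi\,d\theta+\theta\,d\phi$ is smooth and closed near $\Lambda$, and has small $L^2$-norm. It has the same periods as $d\theta$. So it defines a flow of net strength $1$ through $\Gamma_i$, with arbitrarily small limiting energy. By Thomson's principle $C_n(\Gamma_i,\Gamma\setminus\Gamma_i)\to\infty$, whereas (A) makes this sequence bounded.
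\end{proof}

Thus the interior $\Omega'$ of $\Lambda$ is a region bounded by $m$ disjoint quasicircles, and $\eta:\Gamma\to\partial\Omega'$ is a homeomorphism.

\subsection{Conductances, random walks and flat surfaces}
\leavevmode\medskip

\noindent{\bf Proof of Theorem~\ref{Th:main}.}
Assume (A), (B) and (C). Part (1) of Definition~\ref{def:conv} is in Lemma~\ref{le:interior}. We prove the other parts for $G_n$; the proofs for $G_n^*$ are the same.

Let $M$ be the modulus in part (2). Then $M$ is the infimum of $\iint_{\Omega'}|d\phi|^2$ over smooth $\phi$ equal to $1$ near $\eta(E)$ and to $0$ near $\eta(F)$. Dually, $1/M$ is the infimum of $\iint_{\Omega'}|\beta|^2$ over closed forms which are smooth near $\Lambda$, vanish near the closure of $\eta(\Gamma\setminus(E\cup F))$, and have integral $1$ along $\eta(E)$. These are the Dirichlet and Thomson principles. Smoothness across $\partial\Omega'$ is no restriction, since a competitor can be extended by quasiconformal reflection and mollified. By Lemma~\ref{le:energy}, the functions $\phi\circ z_n$ give $\limsup C_n(E,F)\le M$. The flows defined by $\beta$ give $\liminf C_n(E,F)\ge M$.

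For part (4), let $X_t$ be the stopped walk and put $W_t=z_n(X_t)$. This is a bounded martingale with uniformly small steps. Let $V_t$ and $B_t$ be the compensators of $|W_t|^2$ and $W_t^2$. Then $|\Delta B|\le\Delta V$, and $V_\infty$ is bounded in $L^2$, uniformly in $n$. By Lemma~\ref{le:interior}, $r_t=(H_n(\eta^2)-z_n^2)(X_t)$ satisfies $|r_t|\le\ep_n\to0$. Both $W^2+r$ and $W^2-B$ are martingales, hence so is $r+B$. Expanding the increments of $|r|^2$ gives
$${\mathbb E}|B_\infty+r_\infty-r_0|^2\le{\mathbb E}\sum_t|\Delta r_t|^2\le\ep_n^2+2\ep_n{\mathbb E}V_\infty\longrightarrow0 .$$
By Doob's inequality, $\sup_t|B_t|\to0$ in probability. So $\Re W$ and $\Im W$ have brackets $V/2+o(1)$ and mixed bracket $o(1)$.

By the martingale invariance principle \cite[Theorem 7.1.4]{EK}, every subsequential limit of $W$, run with the clock $V/2$, is a Brownian path up to some final time. This path stays in $\Lambda$ and ends on $\partial\Omega'$. Brownian motion leaves $\Lambda$ immediately after it first hits one of the Jordan curves of $\partial\Omega'$. The final time is therefore the first hitting time. This proves (4). Part (3) follows by applying (4) to arbitrary sequences of starting vertices.

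Conversely, suppose that every subsequence has a conformally convergent subsequence. Then (B) and (C) follow from part (2). If (A) failed, there would be arcs $I_l$ shrinking to $x$ and indices $n_l\to\infty$ with $C_{n_l}(I_l,F)\ge\ep/2$. In a conformal limit of the $G_{n_l}$, the modulus between $\eta(I_l)$ and $\eta(F)$ would be at least $\ep/2$ for every $l$. This is impossible, since $\eta(I_l)$ shrinks to a point. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem~\ref{Th:disc}.}
Condition (C) is vacuous, and we verify (B$'$) for arcs. Choose $[a,b]$ strictly between $E$ and $E'$, and $[c,d]$ strictly between $F$ and $F'$. Up to scaling, the conjugate of the minimizer for $C_n([b,c],[d,a])$ is the dual minimizer between the two complementary sets of boundary faces. Hence for large $n$,
$$C_n^*(E,F)\le C_n([b,c],[d,a])^{-1}\le C_n^*(E',F').$$
By (\ref{eq:recip}) and (A), the middle term is $C_n([a,b],[c,d])+o(1)$. Since this conductance lies between $C_n(E,F)$ and $C_n(E',F')$, (B$'$) follows. \hfill$\Box$

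\medskip
\noindent{\bf Proof of Corollary~\ref{Cor:flat}.}
Parts (2) and (3) give the convergence of the area and of $g_n$. Let $\phi$ be smooth, equal to $1$ near $\eta(\Gamma_1)$ and to $0$ near the other components. By orthogonality and Lemma~\ref{le:energy}, the energy of $g_n-\phi\circ z_n$ tends to $\iint_{\Omega'}|d(g-\phi)|^2$, which can be made arbitrarily small. Pairing $g_n$ with $\phi'\circ z_n$, for any smooth $\phi'$, now shows that its boundary currents converge weakly to those of $g$. This gives the boundary lengths. On each component the currents have one sign and the limit has no atoms, so their primitives converge uniformly.

Write $*dg=\beta+dq$, where $\beta=\sum_{j\ge2}a_j\,d\arg(w-w_j)$ with $w_j\in z(D_j)$. The function $q$ is harmonic, has finite energy, and is continuous on $\Lambda$, as one sees by mapping $\Omega'$ to a circle domain. Replace the $a_j$ by numbers tending to them, so that the resulting form $\beta_n$ has the net currents of $g_n$ as its periods. Then there is a function $q_n$ on $G_n^*$ with
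$$c(e)\,dg_n(e)=\int_{z_n(e^*)}\beta_n+dq_n(e^*).$$
It remains to show that $q_n-q\circ z_n$ is uniformly close to a constant, with $q$ extended continuously to $\CC$.

By the first paragraph, this holds on each $\Gamma_j$, with a constant $b_{n,j}$. Let $\tilde q$ be smooth and close to $q$, both uniformly and in energy. By the first paragraph, (\ref{eq:ortho}) and Lemma~\ref{le:energy}, the energy of $q_n-\tilde q\circ z_n$ is small for large $n$. Since (C) also holds for the dual, $b_{n,j}-b_{n,1}\to0$.

Finally, run the dual walk until it reaches $\Gamma$. The sum of $c\,dg_n$ along it has mean zero. The integral of $\beta_n$ along its image is bounded in $L^2$, because by Taylor's formula it is a martingale with bracket $O(V_\infty)$ plus $O(V_\infty)$. By part (4), its mean tends to the Brownian value, which is zero. Thus $q_n-H_nq_n\to0$ uniformly, and part (3) completes the proof. \hfill$\Box$

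\begin{Rem}
Condition (B$'$) holds whenever $G_n$ is isomorphic to $G_n^*$ by a map that preserves conductances and moves boundary vertices by $o(1)$. Theorem~\ref{Th:main} therefore applies to every such sequence satisfying (A) and (C).
\end{Rem}

\begin{Rem}
Subsequences are unavoidable, since the hypotheses allow $(G_n)$ to alternate between different conformal structures. The proof uses compactness and gives no rate of convergence.
\end{Rem}

\end{document}
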